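\documentclass[a4paper,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\CP{{\mathbb{CP}^2}}
\def\dist{\operatorname{dist}}
\def\sys{\operatorname{sys}}
\def\Re{\operatorname{Re}}
\def\hyp{{\mathrm{hyp}}}
\def\FS{{\mathrm{FS}}}
\def\G{{\mathcal G}}

\title[Short geodesics of random plane curves]{Poisson limit theorems for the short geodesics of random plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the systole of a random complex plane curve of degree $d$. In the induced Fubini--Study metric it has order $1/d$ and a Weibull limit law. In the hyperbolic metric it is asymptotic to $2\pi^2/\log d$, with Gumbel fluctuations. In both cases the bottom of the length spectrum converges to a Poisson process. The proof combines estimates for the correlation functions of almost singular points with a comparison between the curve and the zero set of an infinite Gaussian series.
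\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the random algebraic curve
$$Z=\{P=0\}\subset\CP,\qquad P(\mathbf t)=\sum_{|\alpha|=d}\sqrt{\frac{d!}{\alpha!}}\,\xi_\alpha \mathbf t^\alpha ,$$
where $\mathbf t=(t_0,t_1,t_2)$ and the $\xi_\alpha$ are iid standard complex Gaussian variables. This is the Kostlan model, and its law is invariant under $U(3)$. Almost surely $Z$ is a smooth Riemann surface of genus $(d-1)(d-2)/2$. For $d\ge4$ it carries two natural metrics. One is the restriction of the Fubini--Study metric $g_\FS$, normalized so that $\CP$ has diameter $\pi/2$. The other is the conformal metric $g_\hyp$ of curvature $-1$.

Given a metric on a closed surface, let $\ell(c)$ be the least length of a loop in the free homotopy class $c$. The \emph{length spectrum} is the multiset of the numbers $\ell(c)$, where $c$ runs over the nontrivial primitive classes, taken up to orientation. Its smallest element is the \emph{systole}, the length of a shortest non-contractible loop.

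The best understood random surfaces of large genus are those sampled from the Weil--Petersson measure. Mirzakhani \cite{M} showed that their systole is less than a small $\epsilon$ with probability of order $\epsilon^2$. The limit law was found a few years later.

\begin{theorem}[Mirzakhani--Petri \cite{MP}]\label{t.MP}
As the genus tends to infinity, the length spectrum of a Weil--Petersson random surface converges in distribution to the Poisson process with intensity $t^{-1}(\cosh t-1)\,dt$.
\end{theorem}

The corresponding problem for algebraic curves was taken up by Gayet \cite{G}, who looked for an analogue of Mirzakhani's estimate, and then by Ancona and Gayet \cite{AG}. Their work gives the following bounds, which are the best that we know of.

\begin{theorem}[Gayet \cite{G}, Ancona--Gayet \cite{AG}]\label{t.AG}
Fix $\epsilon>0$ and let $d\to\infty$. The probability that $\sys(Z,g_\FS)\le\epsilon d^{-1/2}$ stays bounded away from zero, and the probability that $\sys(Z,g_\FS)\ge d^{-4-\epsilon}$ tends to one.
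\end{theorem}

This leaves the exponent anywhere between $1/2$ and $4$. For the hyperbolic metric we know of no earlier asymptotic result. We solve the problem for both metrics, and obtain in each case the analogue of Theorem~\ref{t.MP}.

\begin{theorem}\label{t.FS}
Let $\ell_1\le\ell_2\le\dots$ be the length spectrum of $(Z,g_\FS)$. As $d\to\infty$, the point process $\{d\,\ell_j\}$ converges in distribution to the Poisson process on $[0,\infty)$ with intensity $4\kappa t^3\,dt$, where $\kappa\approx0.0018$ is an explicit constant. In particular,
$$\P\big(d\cdot\sys(Z,g_\FS)>t\big)\to e^{-\kappa t^4}.$$
\end{theorem}

\begin{theorem}\label{t.hyp}
There is a constant $\kappa'\in(0,\infty)$ with the following property. Let $\ell_1\le\ell_2\le\dots$ be the length spectrum of $(Z,g_\hyp)$. As $d\to\infty$, the point process $\{d\,e^{-2\pi^2/\ell_j}\}$ converges in distribution to the Poisson process on $[0,\infty)$ with intensity $2\kappa't\,dt$. In particular, for every real $\tau$,
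$$\P\Big(\frac{2\pi^2}{\sys(Z,g_\hyp)}-\log d\le\tau\Big)\to\exp(-\kappa'e^{-2\tau}).$$
\end{theorem}

Thus the hyperbolic systole is asymptotic to $4\pi^2$ divided by the logarithm of the genus. Unlike a Weil--Petersson surface, a random plane curve lies in the thin part of moduli space with probability tending to one. The proofs also show that, for both metrics, a shortest loop is non-separating with probability tending to one.

The constant $\kappa$ is computed in Appendix~\ref{s.kappa}. The constant $\kappa'$ is given by \eqref{e.kappa'} in terms of the hyperbolic metric of a random transcendental curve; we do not have its numerical value.

In one dimension less, an almost singular point is a pair of close roots. Poisson limits for such pairs were obtained by Michelen and Yakir \cite{MY} and by Feng and Yao \cite{FY}. For degenerating surfaces of fixed genus, the relation between a pinching parameter and the hyperbolic length is classical; see Wolpert \cite{W}. The difficulty in Theorem~\ref{t.hyp} is that the genus grows, while the hyperbolic metric depends on the whole curve.

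\section{A sketch of the proof and the plan of the paper}

Short loops come from points where $Z$ is almost singular. To describe these points we use the metric $g=d\,g_\FS$, in which $\CP$ has volume $\pi^2d^2/2$. We put
$$L=\log d,\qquad \eta=d^{-1/2}.$$
A \emph{frame} at $x\in\CP$ is a unitary matrix $U$ whose first column spans $x$. It defines a chart and a polynomial on $\C^2$,
$$\iota_x(z)=[U(1,\eta z)],\qquad f_x(z)=P(U(1,\eta z)).$$
Write
$$v(x)=f_x(0),\quad b(x)=\nabla f_x(0),\quad H(x)=\nabla^2f_x(0),\quad m(x)=\max_{|z|\le3}|f_x(z)|,$$
and let $\sigma_1(x)\ge\sigma_2(x)$ be the singular values of $H(x)$. The numbers $|v|$, $|b|$, $\sigma_i$ and $m$ do not depend on the frame. Where the frame matters, we use a fixed Borel choice.

Call $x$ \emph{critical} if $b(x)=0$, and set $r(x)=d\,|v(x)|$. A \emph{neck} is a critical point with
$$r(x)\le L^{30},\qquad \sigma_2(x)\ge L^{-11},\qquad m(x)\le L .$$
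The limit of $f_x$ at a neck is described by the series
$$F(z)=\sum_{|\alpha|\ge2}\xi_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad z\in\C^2,$$
whose Hessian at $0$ we denote by $H_F$. Let $\mathcal H$ be the space of entire functions on $\C^2$, with locally uniform convergence.

\begin{theorem}\label{t.necks}
For every $M>0$, the pairs $(r(x),f_x)$, taken over the necks with $r(x)\le M$, converge in distribution to the Poisson process on $[0,M]\times\mathcal H$ with intensity
$$r\,dr\otimes|\det H_F|^2\,\P(dF).$$
Moreover, the probability that two distinct necks are within $g$-distance $L$ tends to zero.
\end{theorem}

Near a neck, $Z$ is the cylinder $u_1u_2=|v|$ in suitable coordinates. We show that every short loop lies in one of these cylinders. The length of the waist is determined by $v$ and $H$, and this gives Theorem~\ref{t.FS}.

For Theorem~\ref{t.hyp} we compare $Z$ with the nodal curve $\{F=0\}$. The gradient of $P$ provides a metric of negative curvature on $Z$. Through the Ahlfors--Schwarz lemma, it bounds $g_\hyp$ from below by local data, and this is enough to pass to the limit.

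The proof of Theorem~\ref{t.necks} separates the non-degeneracy of linear functionals at nearby points from clustering at distant points. This technique is due to Nazarov and Sodin \cite{NS}, and was developed for real zeros by Do and Vu \cite{DV}. Lemma~\ref{l.cover} is a two-variable form of the repulsion argument in \cite{DV}.

\subsection*{Outline of the paper}
Section~\ref{s.repulsion} contains the repulsion estimates, and Section~\ref{s.local} describes the curve near a neck. Theorem~\ref{t.FS} is deduced from Theorem~\ref{t.necks} in Section~\ref{s.FS}. In Section~\ref{s.hypest} we estimate the hyperbolic metric, and in Section~\ref{s.hyp} we deduce Theorem~\ref{t.hyp}. Section~\ref{s.corr}, which uses nothing from Sections~\ref{s.local}--\ref{s.hyp}, proves the correlation estimates and Theorem~\ref{t.necks}.

\subsection*{Notational convention}
The degree $d$ is always large. Distances, lengths, volumes and Laplacians refer to $g$ unless we say otherwise. We write $A\lesssim B$ for $A\le CB$. Constants are absolute, except that they may depend on the parameters $k$ and $\theta$ where these occur.

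\section{Repulsion of the necks}\label{s.repulsion}

\subsection{Uniform estimates}
By unitary invariance, in any frame
\begin{equation}\label{e.series}
f_x(z)=\sum_{|\alpha|\le d}c_{|\alpha|}\,\xi_\alpha\frac{z^\alpha}{\sqrt{\alpha!}},\qquad c_k^2=\prod_{j<k}\Big(1-\frac jd\Big),
\end{equation}
with new iid standard coefficients $\xi_\alpha$. Hence $v,b,H$ are independent, $(v,b)$ is a standard Gaussian vector in $\C^3$, and $H$ has the law of $(1-1/d)^{1/2}H_F$. The singular values of the complex symmetric Gaussian matrix $H_F$ have a classical law \cite{H}: the pair $(y_1,y_2)=(\sigma_1^2/2,\sigma_2^2/2)$ has density
\begin{equation}\label{e.sv}
2(y_1-y_2)e^{-y_1-y_2},\qquad y_1>y_2>0 .
\end{equation}
In particular $\P(\sigma_2(x)\le\delta)\lesssim\delta^2$.

In the chart $\iota_x$ we have $g=(1+O(|z|^2/d))|dz|^2$ for $|z|\le\sqrt d$. Let $y=\iota_x(a)$ and $s=(1+|a|^2/d)^{1/2}$, so that $1/s=\cos(\eta\dist(x,y))$. Rotating in the plane spanned by $(1,0)$ and $(0,a)$ gives a frame at $y$ in which
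\begin{equation}\label{e.move}
f_y(z)=s^{-d}\Big(1-\frac{\langle z,a\rangle}d\Big)^d f_x\Big(\frac{a+Bz}{1-\langle z,a\rangle/d}\Big).
\end{equation}
Here $B$ acts as $1$ on $\C a$ and as $s$ on $a^\perp$. The derivative at $z=0$ of the argument of $f_x$ is the matrix $D$ that acts as $s^2$ on $\C a$ and as $s$ on $a^\perp$. Therefore
\begin{equation}\label{e.jets}
v(y)=s^{-d}f_x(a),\qquad b(y)=s^{-d}\big(D^T\nabla f_x(a)-f_x(a)\,\bar a\big).
\end{equation}
If $|a|\le1$, then \eqref{e.move} gives $|f_y-f_x|\lesssim m(x)|a|$ on the unit ball. By Cauchy's estimates,
\begin{equation}\label{e.lip}
|b(y)-b(x)|+\|H(y)-H(x)\|\lesssim m(x)|a| .
\end{equation}

At a critical point the derivative of $b$ is $a\mapsto Ha-v\bar a$, by \eqref{e.jets}. Its real Jacobian has modulus $J=\prod_{i=1,2}|\sigma_i^2-|v|^2|$, as in \cite{DSZ}. The weighted Kac--Rice formula \cite[Chapter 6]{AW} states that, for Borel $\Phi\ge0$,
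\begin{equation}\label{e.KR}
\E\sum\Phi(x_1,\dots,x_k,P)=\iint\E\Big[\Phi\prod_iJ(x_i)\,\Big|\,v(x_i)=v_i,\ b(x_i)=0\Big]\,p_{\mathbf x}(\mathbf v,0)\,d\mathbf v\,d\mathbf x .
\end{equation}
The sum is over $k$-tuples of distinct critical points, and $p_{\mathbf x}$ is the joint density of the $(v(x_i),b(x_i))$. This density exists by Lemma~\ref{l.nondeg} below.

Let $\P_{x,v_0}$ be the law of $P$ given $v(x)=v_0$ and $b(x)=0$. For $k=1$, formula \eqref{e.KR} yields
\begin{equation}\label{e.one}
\E\sum_{x\text{ neck}}\Phi(x,P)\lesssim\int_0^{L^{30}}\sup_{x,\ |v_0|=r/d}\E_{x,v_0}\big[(1+\sigma_1(x)^4)\,\Phi(x,P)\big]\,r\,dr .
\end{equation}

\begin{lemma}\label{l.sup}
Under $\P$, or under $\P_{x,v_0}$ with $|v_0|\le1$, the supremum of $m$ over any fixed ball of radius $1$ exceeds $t$ with probability $\lesssim e^{-ct^2}$.
\end{lemma}

\begin{proof}
Let $y$ be the center. By \eqref{e.move} and \eqref{e.series}, the supremum is $\lesssim\sum|\xi_\alpha|6^{|\alpha|}/\sqrt{\alpha!}$, where the $\xi_\alpha$ are the coefficients of $f_y$. Under either law, each $\xi_\alpha$ is Gaussian with variance at most $1$ and mean of modulus at most $1$. The triangle inequality for the subgaussian norm finishes the proof.
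\end{proof}

\subsection{Repulsion estimates}

\begin{lemma}\label{l.newton}
Suppose that $m(x)\le L$, $\sigma_2(x)\ge L^{-11}$ and $|v(x)|\le L^{-13}$. Then there is at most one critical point $\iota_x(a)$ with $|a|\le L^{-13}$. If $2|b(x)|/\sigma_2(x)\le L^{-13}$, there is one with $|a|\le2|b(x)|/\sigma_2(x)$.
\end{lemma}

\begin{proof}
By \eqref{e.jets}, the critical points are the zeros of $G(a)=D^T\nabla f_x(a)-f_x(a)\bar a$. For $|a|\le L^{-13}$, the real derivative of $G$ differs from $H(x)$ by $O(|v(x)|+L|a|)=O(L^{-12})$, which is less than $\sigma_2(x)/2$. So $a\mapsto a-H(x)^{-1}G(a)$ is $\frac12$-Lipschitz on this ball. Both claims follow, since $G(0)=b(x)$.
\end{proof}

\begin{lemma}\label{l.cover}
Let $\Omega\subset\CP$ be a Borel set, and let $N\ge1$, $0<\beta\le1$ and $0<\delta\le\infty$. Let $\Omega'$ be the $\beta/N$-neighborhood of $\Omega$. Under $\P$ or $\P_{x,v_0}$, the probability that some $y\in Z\cap\Omega$ has $m(y)\le N$, $|b(y)|\le\beta$ and $\sigma_2(y)\le\delta$ is
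$$\lesssim\Big(\frac N\beta\Big)^4\int_{\Omega'}\P\big(|v(y')|\le C\beta^2/N,\ |b(y')|\le C\beta,\ \sigma_2(y')\le\delta+C\beta\big)\,dy',$$
where the probability in the integrand refers to the same law.
\end{lemma}

\begin{proof}
Suppose that such a $y$ exists. By \eqref{e.jets}, \eqref{e.lip} and Taylor's formula, every $y'=\iota_y(a)$ with $|a|\le\beta/N$ satisfies the three inequalities in the integrand. These points fill a volume $\gtrsim(\beta/N)^4$. Now apply Markov's inequality.
\end{proof}

Let $\G$ be the event that the following four statements hold.
\begin{itemize}
\item[(G1)] $m\le L$ on $\CP$.
\item[(G2)] Every $y\in Z$ with $|b(y)|\le\eta L^4$ has $\sigma_2(y)\ge L^{-10}$.
\item[(G3)] $|b|\ge1/d$ on $Z$.
\item[(G4)] Distinct necks are at distance more than $L$.
\end{itemize}
By Lemma~\ref{l.sup}, (G1) fails with probability $O(d^2e^{-cL^2})$. For $\Omega=\CP$ and $N=L$, the bound in Lemma~\ref{l.cover} is $O(d^2L^2\beta^4\min(1,\delta+\beta)^2)$. Hence, on (G1), statements (G2) and (G3) fail with probabilities $O(L^{-2})$ and $O(L^2d^{-2})$. Statement (G4) is covered by Theorem~\ref{t.necks}. Thus $\P(\G)\to1$.

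\section{Local description of the curve}\label{s.local}

For $x\in\CP$, consider the form $\omega_x=dz_1/\partial_2f_x=-dz_2/\partial_1f_x$ on the smooth curve $Z$. On a tangent vector $e$ it takes the value $\det(e,e')/(\nabla f_x\cdot e')$, for any transversal vector $e'$. Since $\det D=s^3$, formula \eqref{e.jets} gives, at $y=\iota_x(a)\in Z$,
\begin{equation}\label{e.omega}
|\omega_x|_g=\frac{s^{3-d}}{|b(y)|}.
\end{equation}
In particular $\omega_x$ is bounded, so it is holomorphic on all of $Z$.

Let $\Lambda=\Lambda(\sigma_1,\sigma_2)$ be the perimeter of the real ellipse $\sigma_1w_1^2+\sigma_2w_2^2=2$. Note that $\Lambda\ge4(2/\sigma_2)^{1/2}$.

\begin{proposition}\label{p.collar}
On $\G$, one can attach to each neck $x$ an annulus $\mathcal C_x\subset Z\cap\iota_x(\{|z|<1\})$, with core curve $\gamma_x$, so that the following holds.

(i) The curves $\gamma_x$ are non-separating. Their free homotopy classes are primitive, and are distinct up to orientation.

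(ii) Every non-contractible loop in $Z$ has length $\gtrsim1/(dL)$. If its length is at most $\eta L^2$, it lies in some $\mathcal C_x$.

(iii) The least length of a loop that winds once around $\mathcal C_x$ is
$$(1+O(1/L))\,\eta\sqrt{r(x)}\,\Lambda(\sigma_1(x),\sigma_2(x)).$$
\end{proposition}

\begin{proof}
By Takagi's factorization, we can choose the frame at a neck $x$ so that $v=-|v|$ and $H=\operatorname{diag}(\sigma_1,\sigma_2)$. Here $v\ne0$ by (G3). Write $f_x(z)=v+\frac12z^TS(z)z$, where $S(z)=2\int_0^1(1-t)\nabla^2f_x(tz)\,dt$, and set
$$w=(H^{-1}S(z))^{1/2}z,\qquad u_{1},u_2=\frac{\sqrt{\sigma_1}\,w_1\pm i\sqrt{\sigma_2}\,w_2}{\sqrt2}.$$
For $|z|\le L^{-13}$ the square root is given by its power series, and $\partial w/\partial z=I+O(1/L)$. The matrix $H^{-1}S$ is symmetric with respect to the bilinear form $H$, and hence so is its square root. Therefore
\begin{equation}\label{e.morse}
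f_x=\tfrac12(\sigma_1w_1^2+\sigma_2w_2^2)-|v|=u_1u_2-|v| .
\end{equation}
Since $L^{-11}\le\sigma_2\le\sigma_1\lesssim L$, the bidisc $|u_1|,|u_2|<L^{-20}$ lies in this coordinate patch and contains the ball $|z|\le L^{-21}$. Let $\mathcal C_x$ be the part of $Z$ in the bidisc, and let $\gamma_x$ be the circle $|u_1|=|u_2|$ in it.

(iii) The conic defined by \eqref{e.morse} in the Euclidean $w$-space is a complete cylinder of non-positive curvature. The curve $\gamma_x$ is its real locus, which is a geodesic because it is fixed by the isometry $w\mapsto\bar w$. So $\gamma_x$ minimizes length in its free homotopy class on the conic, and its length there is $|v|^{1/2}\Lambda=\eta\sqrt r\Lambda$. Passing from $w$ to the metric $g$ changes lengths by a factor $1+O(1/L)$.

(i) On $\mathcal C_x$ we have $\omega_x=\pm\det(\partial z/\partial u)\,du_1/u_1$. Hence
$$\Big|\int_{\gamma_x}\omega_x\Big|=(1+O(1/L))\frac{2\pi}{\sqrt{\sigma_1\sigma_2}}\gtrsim\frac1L .$$
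So the simple curve $\gamma_x$ is nonzero in homology. It is therefore non-separating and primitive. If $x'$ is another neck, then (G3), (G4) and \eqref{e.omega} give $|\omega_x|_g\le d\,e^{-cL^2}$ on $\gamma_{x'}$, a curve of length less than $1$. Thus $\gamma_{x'}$ is not homologous to $\pm\gamma_x$.

(ii) Let $y\in Z$, and choose the frame so that $b(y)$ points along the second axis. By (G1) and Rouch\'e's theorem, the zero set of $f_y$ in the bidisc of radius $c|b(y)|/L$ is a graph over a disc. So a non-contractible loop through $y$ has length $\gtrsim|b(y)|/L$. With (G3), this proves the first claim.

If the length is at most $\eta L^2$, then $|b(y)|\le\eta L^4$, and $\sigma_2(y)\ge L^{-10}$ by (G2). Lemma~\ref{l.newton} gives a critical point $x=\iota_y(a)$ with $|a|\le2\eta L^{14}$. By \eqref{e.jets} and \eqref{e.lip}, we have $|v(x)|\lesssim\eta^2L^{29}$ and $\sigma_2(x)\ge L^{-11}$. So $x$ is a neck. The loop stays within distance $3\eta L^{14}$ of $x$, and hence lies in $\mathcal C_x$.
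\end{proof}

\section{Proof of Theorem~\ref{t.FS} assuming Theorem~\ref{t.necks}}\label{s.FS}

A loop of $g$-length $\ell$ has Fubini--Study length $\eta\ell$, and $d\eta^2=1$. Fix $t>0$. A primitive loop inside $\mathcal C_x$ winds exactly once around it. So Proposition~\ref{p.collar} shows that, on $\G$, the points $d\,\ell_j$ in $[0,t]$ are exactly the points in $[0,t]$ of a family
$$(1+O(1/L))\sqrt{r(x)}\,\Lambda(\sigma_1(x),\sigma_2(x)),$$
indexed by the necks.

A neck that contributes such a point has $r\lesssim t^2\sigma_2$. By \eqref{e.one}, the expected number of necks with $M<r\lesssim t^2\sigma_2$ tends to zero as $M\to\infty$, uniformly in $d$. To the necks with $r\le M$ we apply Theorem~\ref{t.necks} and the continuous mapping theorem.

Letting $M\to\infty$, we find that the limit is the image of the Poisson process of Theorem~\ref{t.necks} under $(r,F)\mapsto\sqrt r\Lambda$. The mean number of its points in $[0,t]$ is
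\begin{equation}\label{e.kappa}
\E\Big[|\det H_F|^2\int_0^{t^2/\Lambda^2}r\,dr\Big]=\kappa t^4,\qquad\kappa=\tfrac12\,\E\big[\sigma_1^2\sigma_2^2\Lambda^{-4}\big],
\end{equation}
where $\sigma_1,\sigma_2$ are now the singular values of $H_F$. \qed

\section{Estimates for the hyperbolic metric}\label{s.hypest}

\subsection{Lower bounds}
Let $K$ be the Gauss curvature of $(Z,g)$. The Gauss equation for a complex curve gives $K\le4/d$. In any chart $\iota_x$, the function $d\log s^2$ is a K\"ahler potential for $g$, so $\Delta\log s^2=4/d$ on $Z$. Also $\Delta\log|\omega_x|_g=K$ wherever $\omega_x\ne0$. Hence \eqref{e.omega} gives
\begin{equation}\label{e.laplace}
\Delta\log|b|^{-2}=2K+4-12/d\qquad\text{on }Z .
\end{equation}

\begin{lemma}\label{l.ahlfors}
Let $\Psi>0$ be a smooth function on $Z$ with $\Delta\log\Psi\ge2K+3$, and let $8/d\le\theta\le1$. Then $g_\hyp\ge\theta\,(\Psi/\max\Psi)^\theta g$.
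\end{lemma}

\begin{proof}
The curvature of $\Psi^\theta g$ is
$$\Psi^{-\theta}\big(K-\tfrac\theta2\Delta\log\Psi\big)\le\Psi^{-\theta}\big((1-\theta)K-\tfrac32\theta\big)\le-\theta(\max\Psi)^{-\theta}.$$
By the Ahlfors--Schwarz lemma \cite{A}, a conformal metric on $Z$ with curvature at most $-q<0$ is at most $g_\hyp/q$.
\end{proof}

On $\G$ we have $1/d\le|b|\le d$ on $Z$. Taking $\Psi=|b|^{-2}$ and $\theta=1/L$, we obtain
\begin{equation}\label{e.global}
g\le e^4L\,g_\hyp\qquad\text{on }Z .
\end{equation}
Near a neck we need a bound that does not grow with $d$. For a critical point $x$, write $\varrho=\dist(x,y)$. Let $W(x)$ be the least $W\ge1$ such that
\begin{equation}\label{e.W}
m(y)\le W(1+\varrho)\quad(y\in\CP),\qquad |b(y)|\ge\frac{\min(\varrho,1)}{W(1+\varrho)^2}\quad(y\in Z).
\end{equation}

\begin{lemma}\label{l.W}
There is $c_0>0$ such that $\E_{x,v_0}W(x)^{c_0}\lesssim1$, uniformly in $x$, $d$ and $|v_0|\le1$.
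\end{lemma}

\begin{proof}
Let $t$ be large. The ball of radius $j$ is covered by $O(j^4)$ unit balls. So by Lemma~\ref{l.sup} and \eqref{e.sv}, outside an event of probability $O(t^{-2})$, we have $\sigma_2(x)\ge1/t$ and $m(y)\le t(1+\varrho)$ for all $y$. Then $\nabla f_x(a)=H(x)a+O(t|a|^2)$ for $|a|\le1$. By \eqref{e.jets}, it follows that $|b(y)|\gtrsim\varrho/t$ for all $y\in Z$ with $\varrho\le c/t^2$.

If $\varrho\ge c/(2t^2)$, the conditional density of $(v(y),b(y))$ is $O(t^{C})$. This follows from Lemma~\ref{l.nondeg}, because a lower bound for a covariance matrix passes to its Schur complements. For $j\ge1$, apply Lemma~\ref{l.cover} with
$$\Omega=\{\max(j-1,c/t^2)\le\varrho<j\},\qquad N=2tj,\qquad\beta=t^{-C'}j^{-2},\qquad\delta=\infty .$$
The resulting bound is $O(t^CN^2\beta^4j^4)$, which is $O(t^{-2}j^{-2})$ if $C'$ is a large constant. Summing over $j$, we conclude that $W(x)\lesssim t^{C'}$ outside an event of probability $O(t^{-2})$.
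\end{proof}

\begin{lemma}\label{l.local}
Fix $0<\theta\le1/6$. On $\G$, for every neck $x$,
$$g\lesssim W(x)^{4\theta}(1+\varrho)\,g_\hyp\qquad\text{on }Z .$$
\end{lemma}

\begin{proof}
Let $\lambda=d\sin^2(\eta\varrho)$, which is comparable to $\varrho^2$ and positive on $Z$. In the chart $\iota_x$ we have $\lambda=|z|^2/s^2$. Since $\log|z|^2$ is plurisubharmonic, $\Delta\log\lambda\ge-4/d$ on $Z$.

The function $\lambda/d$ is smooth on $\CP$ and does not depend on $d$, so the $g$-Hessian of $\lambda$ is bounded. As $Z$ is a minimal surface, $\Delta\lambda\lesssim1$ on $Z$. Hence $\Delta\log(C_0+\lambda)\lesssim1/C_0$. By \eqref{e.laplace}, for a large absolute constant $C_0$ the function
$$\Psi=\frac{\lambda}{|b|^2(C_0+\lambda)^3}$$
satisfies the hypothesis of Lemma~\ref{l.ahlfors}.

The second inequality in \eqref{e.W} gives $\Psi\lesssim W^2$. The first, together with \eqref{e.lip} and $b(x)=0$, gives $|b|\lesssim W\varrho$, and so $\Psi\gtrsim W^{-2}(1+\varrho)^{-6}$. Now apply Lemma~\ref{l.ahlfors}.
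\end{proof}

\subsection{Short hyperbolic geodesics}
For a primitive class $c$, let $\ell_\hyp(c)$ be the length of its hyperbolic geodesic, and set
$$X(c)=2\pi^2/\ell_\hyp(c),\qquad T(c)=d\,e^{-X(c)}.$$
For a neck $x$ put $A(x)=|v(x)|e^{X(\gamma_x)}$, so that $T(\gamma_x)=r(x)/A(x)$.

\begin{lemma}\label{l.annuli}
Fix $t>0$ and $0<\theta\le1/6$. On $\G$, for $d$ large, every primitive class $c$ with $T(c)\le t$ is, up to orientation, the class of $\gamma_x$ for a neck $x$, and
$$A(x)\lesssim\sigma_2(x)\,W(x)^{12\theta}.$$
\end{lemma}

\begin{proof}
Write $X=X(c)$. The annular cover of $Z$ associated with $c$ is a holomorphic map $\phi$ from the cylinder $\{|\Re\zeta|<X/2\}/2\pi i\mathbb Z$ to $Z$. It pulls the hyperbolic line element back to
$$\frac{(\pi/X)\,|d\zeta|}{\cos(\pi\Re\zeta/X)},$$
and it maps the circle $\Re\zeta=0$ onto the geodesic $\gamma$ in the class $c$.

Let $q=\frac12\min(X,4L)-1$. On $\{|\Re\zeta|\le q\}$ the density above is at most $\pi/2$. By \eqref{e.global}, the image of this set has diameter $O(L^{3/2})$. In a chart centered within distance $1$ of the image, $\phi$ is thus a map into $\C^2$. The number
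$$R=\max\Big(2,\max_{|\Re\zeta|\le q}|\phi|\Big)$$
is $O(L^{3/2})$. The coefficients of $\phi=\sum_{k\in\mathbb Z} a_ke^{k\zeta}$ satisfy $|a_k|\le Re^{-|k|q}$, and therefore
\begin{equation}\label{e.laurent}
|\phi'(\zeta)|\lesssim R\,e^{|\Re\zeta|-q}\qquad\text{for }|\Re\zeta|\le q-1 .
\end{equation}
So $\gamma$ has $g$-length $O(L^{3/2}e^{-q})$. The lower bound in Proposition~\ref{p.collar}(ii) forces $X<4L$, that is, $q=X/2-1$. Since $e^{-X/2}\le\sqrt t\,\eta$, the $g$-length of $\gamma$ is at most $\eta L^2$. Hence $\gamma$ lies in some $\mathcal C_x$ and winds once around it.

We now use the chart $\iota_x$ and improve the bound on $R$. Let $\mu=W(x)^{2\theta}$. We have $|\phi|\le1$ on $\Re\zeta=0$, so \eqref{e.laurent} gives $|\phi|\le2$ for $|\Re\zeta|\le q-\log R-C$. On the rest of $\{|\Re\zeta|\le q\}$, Lemma~\ref{l.local} gives $|\phi'|\lesssim\mu(1+|\phi|)^{1/2}$. Integrating along horizontal segments, we get $\sqrt R\lesssim\mu\log R$, and so $R\lesssim\mu^3$.

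By \eqref{e.laurent} once more, $\gamma$ has $g$-length $O(\mu^3e^{-X/2})$. By Proposition~\ref{p.collar}(iii), this length is $\gtrsim(|v|/\sigma_2)^{1/2}$. Thus $|v|e^X\lesssim\sigma_2\mu^6$.
\end{proof}

\subsection{Comparison with the nodal curve}
Let $F\in\mathcal H$ have a non-degenerate critical point at $0$, with $F(0)=0$. Suppose that $Y=\{F=0\}\setminus\{0\}$ is smooth and carries a complete conformal metric $g_Y$ of curvature $-1$. Such a metric is unique. The two branches of the node are cusps of $Y$. They have local parametrizations $\phi_\pm(\zeta)$, with $\phi_\pm(0)=0$, in which $g_Y=|d\zeta|^2/(|\zeta|\log|\zeta|)^2$, and these are unique up to a rotation of $\zeta$. Define
$$A(F)=\big|\phi_+'(0)^TH_F\,\phi_-'(0)\big|\in(0,\infty).$$
This number is unchanged by a unitary change of variables, or by multiplying $F$ by a constant of modulus one. It is measurable in $F$, since $g_Y$ is the decreasing limit of the hyperbolic metrics of the surfaces $Y\cap\{|z|<R\}$.

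\begin{lemma}\label{l.limit}
Consider a sequence of polynomials satisfying $\G$, with $d\to\infty$, and of necks $x$ for which $r(x)$ and $W(x)$ are bounded. Suppose that $f_x\to F$ in $\mathcal H$ and $\det H_F\ne0$. Then $A(F)$ is defined and $A(x)\to A(F)$.
\end{lemma}

\begin{proof}
We may pass to subsequences freely. By Hurwitz's theorem, each point of $Y$ is a limit of zeros of $f_x$. So \eqref{e.jets} and \eqref{e.W} show that $\nabla F\ne0$ on $Y$. Near each point of $Y$, both $Y$ and $Z$ are then graphs over one disc, and the graphs converge.

On such a disc, write $g_\hyp=e^{2h}|d\zeta|^2$. The function $h$ is locally bounded above by the Schwarz lemma, and bounded below by Lemma~\ref{l.local}, uniformly along the sequence. Also $h$ solves $\Delta_\zeta h=e^{2h}$. By elliptic estimates, a subsequence of the metrics $g_\hyp$ converges smoothly on compact sets to a conformal metric $g_\infty$ on $Y$ of curvature $-1$. Lemma~\ref{l.local} gives $g_\infty\ge c(1+|z|)^{-1}|dz|^2$ for some $c>0$. So unbounded paths in $Y$ have infinite length.

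It remains to examine the node. Since $f_x\to F$ and $\det H_F\ne0$, the coordinates \eqref{e.morse} exist on a fixed bidisc $|u_1|,|u_2|<\rho$. Along a subsequence they converge, together with the frames used to define them, to coordinates in which $F=u_1u_2$.

Write $X=X(\gamma_x)$, and realize the annular cover of $\gamma_x$ as $\{e^{-X}<|\zeta|<1\}$. The part of $Z$ in the bidisc is the annulus $|v|/\rho<|u_1|<\rho$. It lifts to the cover by an injective holomorphic map $\psi_+(u_1)$, which we may take to have winding number $1$ about $0$. In particular $X\ge\log(\rho^2/|v|)\to\infty$. The map
$$\psi_-(u_2)=e^{-X}/\psi_+(|v|/u_2)$$
has the same properties.

The functions $\log(\psi_\pm(u)/u)$ are single-valued. So the mean $m_\pm$ of $\log|\psi_\pm(u)/u|$ over a circle centered at $0$ does not depend on the radius. From $|\psi_\pm|<1$ and the definition of $\psi_-$ we get
\begin{equation}\label{e.means}
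m_\pm\le\log(1/\rho),\qquad m_++m_-=-X-\log|v|=-\log A(x).
\end{equation}
The sequence $A(x)$ is bounded. Indeed, $A(x)\le r(x)$ if $T(\gamma_x)\ge1$, and otherwise Lemma~\ref{l.annuli} applies. So $m_+$ and $m_-$ are bounded.

By Montel's theorem, we may assume that $\psi_\pm\to\chi_\pm$ on $0<|u|<\rho$. The limits are not identically zero, because the $m_\pm$ are bounded. They are bounded, have no zeros in the punctured disc, and have winding number $1$. Hence they extend to $u=0$ with a simple zero, $|\chi_\pm|<1$, and $m_\pm\to\log|\chi_\pm'(0)|$.

As $X\to\infty$, the hyperbolic metric of $\{e^{-X}<|\zeta|<1\}$ tends to $|d\zeta|^2/(|\zeta|\log|\zeta|)^2$. So on the two branches $g_\infty$ is the pullback of this metric by $\chi_\pm$. Thus $g_\infty$ is complete, $g_\infty=g_Y$, and $\phi_\pm$ are the local inverses of $\chi_\pm$. Since $F=u_1u_2$, we obtain from \eqref{e.means} that
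$$A(x)\to|\chi_+'(0)\chi_-'(0)|^{-1}=A(F).\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{t.hyp} assuming Theorem~\ref{t.necks}}\label{s.hyp}

Fix $t>0$, and take $\theta=\min(1/6,c_0/72)$ with $c_0$ as in Lemma~\ref{l.W}. By Lemma~\ref{l.annuli} and Proposition~\ref{p.collar}(i), on $\G$ the points $d\,e^{-2\pi^2/\ell_j}$ in $[0,t]$ are exactly the numbers $r(x)/A(x)$ in $[0,t]$, with one point for each such neck.

We first discard the necks with large $r$. If $r/A\le t$, then $\sigma_2W^{12\theta}\gtrsim r/t$ by Lemma~\ref{l.annuli}. By Lemma~\ref{l.W} and the Cauchy--Schwarz inequality, $\E_{x,v_0}[(1+\sigma_1^4)\sigma_2^3W^{36\theta}]\lesssim1$. So \eqref{e.one} gives
\begin{equation}\label{e.tail}
\E\big[1_\G\,\#\{\text{necks with } r>M,\ r/A\le t\}\big]\lesssim\int_M^\infty\frac{t^3}{r^3}\,r\,dr=\frac{t^3}M .
\end{equation}

Now consider the necks with $r\le M$. By \eqref{e.one} and Lemma~\ref{l.W}, the expected number of those with $W>N$ tends to zero as $N\to\infty$, uniformly in $d$. Hence the point process of the quadruples $(r(x),f_x,W(x),A(x))$, restricted to $\G$, is tight on $[0,M]\times\mathcal H\times[1,\infty)\times[0,\infty]$.

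Take a subsequential limit. Its first two coordinates form the Poisson process of Theorem~\ref{t.necks}, and $\det H_F\ne0$ at each of its points. By Skorokhod's representation theorem and Lemma~\ref{l.limit}, the last coordinate of each point is $A(F)$. In particular, $A(F)$ is defined for almost every $F$. All subsequential limits therefore give the same law to the numbers $r/A$, so these converge in distribution.

By \eqref{e.tail} we may let $M\to\infty$. The limit is the image of the Poisson process of Theorem~\ref{t.necks} under $(r,F)\mapsto r/A(F)$. The mean number of its points in $[0,t]$ is $\kappa't^2$, where
\begin{equation}\label{e.kappa'}
\kappa'=\tfrac12\,\E\big[|\det H_F|^2A(F)^2\big].
\end{equation}
This is positive because $A(F)>0$. It is finite by Fatou's lemma and \eqref{e.tail} with $M=t=1$, since the points with $r\le1$ have finite mean. \qed

\section{Estimates for correlation functions}\label{s.corr}

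\subsection{Non-degeneracy and clustering}

\begin{lemma}\label{l.nondeg}
Let $k\ge1$ and $0<\rho\le1$, and let $d$ be large in terms of $k$ only. If $x_1,\dots,x_k$ have mutual distances at least $\rho$, then the covariance matrix of $(v(x_i),b(x_i))_{i\le k}$ is at least $c\rho^{C}I$, where $c$ and $C$ depend only on $k$.
\end{lemma}

\begin{proof}
The covariance matrix is $QQ^*$, where $Q$ maps the coefficients $(\xi_\alpha)$ to these jets. It is enough to find a right inverse of $Q$ of norm $O(\rho^{-C})$.

Fix $i$ and work in the chart $\iota_{x_i}$. For $j\ne i$ write $x_j=\iota_{x_i}(a_j)$, so that $|a_j|\ge\rho$. Consider
$$p(z)\prod_{j\ne i}\Big(1-\frac{\langle z,a_j\rangle}{|a_j|^2}\Big)^2,$$
where we omit the factor of any $x_j$ on the line at infinity. Given a jet of norm one at $0$, we can choose an affine function $p$ so that this polynomial has that jet and has coefficients $O(\rho^{-C})$.

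The degree of the polynomial is at most $2k-1$. As a form of degree $d$, it therefore vanishes to second order on the line at infinity, and so at every $x_j$ with $j\ne i$. By \eqref{e.series}, its coefficient vector $(\xi_\alpha)$ has norm $O(\rho^{-C})$. Summing over $i$ gives the right inverse.
\end{proof}

\begin{lemma}\label{l.cluster}
If $\dist(x,y)\ge L\ge2R$ and $|z|,|z'|\le R$, then
$$\big|\E f_x(z)\overline{f_y(z')}\big|\le e^{R^2}e^{-(L-2R)^2/2}.$$
\end{lemma}

\begin{proof}
We have $\E P(\mathbf t)\overline{P(\mathbf t')}=\langle\mathbf t,\mathbf t'\rangle^d$. So the left side is at most
$$(1+R^2/d)^d\cos^d\big(\eta\dist(\iota_x(z),\iota_y(z'))\big).$$
Now use $\cos u\le e^{-u^2/2}$ on $[0,\pi/2]$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.necks}}
By Lemma~\ref{l.newton}, distinct necks are always at distance at least $L^{-14}$. We apply \eqref{e.KR} to $k$-tuples of distinct necks. Call a tuple \emph{close} if two of its points are within distance $L$, and \emph{separated} otherwise.

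The close tuples fill a volume $O(L^4d^{2k-2})$. For those with mutual distances at least $L^{-14}$, Lemma~\ref{l.nondeg} gives $p_{\mathbf x}\le L^{C}$. At a neck we have $J\lesssim L^4$, and each $v_i$ ranges over a disc of area $\pi L^{60}d^{-2}$. Hence the expected number of close $k$-tuples of necks is $O(L^{C}d^{-2})$. The case $k=2$ proves the last assertion of the theorem.

Next take any sequence of separated tuples, and values $|v_i|\le M/d$. By \eqref{e.series} and Lemma~\ref{l.cluster}, the covariance of $(f_{x_1},\dots,f_{x_k})$ converges locally uniformly to that of $k$ independent copies of $\sum_\alpha\xi_\alpha z^\alpha/\sqrt{\alpha!}$. By Cauchy's formula the same is true for derivatives. Thus $p_{\mathbf x}(\mathbf v,0)\to\pi^{-3k}$.

By Gaussian regression, the conditional law of $(f_{x_1},\dots,f_{x_k})$ in \eqref{e.KR} converges in $\mathcal H^k$ to that of $k$ independent copies of $F$. The conditions $\sigma_2\ge L^{-11}$ and $m\le L$ then hold with conditional probability tending to one. Each $J(x_i)$ has bounded moments and converges, jointly with $f_{x_i}$, to $|\det H_F|^2$. As the sequence was arbitrary, these limits are uniform over separated tuples.

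The separated tuples have volume $(1+o(1))(\pi^2d^2/2)^k$. With $|v_i|=r_i/d$, each point therefore contributes the factor
$$\frac{\pi^2d^2}2\cdot\frac1{\pi^3}\cdot\frac{2\pi r_i\,dr_i}{d^2}=r_i\,dr_i .$$
Let $\varphi_1,\dots,\varphi_k$ be bounded, continuous and non-negative on $[0,M]\times\mathcal H$. Summing over $k$-tuples of distinct necks with $r\le M$, we have shown that
$$\E\sum\prod_{i=1}^k\varphi_i(r(x_i),f_{x_i})\to\prod_{i=1}^k\int_0^M\E\big[|\det H_F|^2\varphi_i(r,F)\big]\,r\,dr .$$
These are the factorial moments of the stated Poisson process.

Expanding powers over set partitions, we see that all moments of $\sum_x\varphi(r(x),f_x)$ converge to those of the corresponding Poisson sum, for every such $\varphi$. That sum has finite exponential moments, so its moments determine its law. Convergence in law of all these sums is equivalent to convergence of the point processes \cite[Chapter 4]{K}. \qed

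\appendix

\section{An explicit computation of $\kappa$}\label{s.kappa}

Let $\mathsf E(q)=\int_0^{\pi/2}(1-q\sin^2u)^{1/2}du$. The ellipse $\sigma_1w_1^2+\sigma_2w_2^2=2$ has perimeter
$$\Lambda=4(2/\sigma_2)^{1/2}\,\mathsf E(1-\sigma_2/\sigma_1).$$
In the variables of \eqref{e.sv}, formula \eqref{e.kappa} becomes
$$\kappa=\frac1{256}\,\E\Big[\frac{y_1y_2^2}{\mathsf E(1-\sqrt{y_2/y_1})^4}\Big].$$
Substitute $y_2=u^2y_1$ and use $\int_0^\infty y^5e^{-(1+u^2)y}dy=120(1+u^2)^{-6}$. This gives
$$\kappa=\frac{15}8\int_0^1\frac{u^5(1-u^2)}{(1+u^2)^6\,\mathsf E(1-u)^4}\,du\approx0.0018 .$$

\begin{thebibliography}{99}

\bibitem{A} L. V. Ahlfors, An extension of Schwarz's lemma, Trans. Amer. Math. Soc. 43 (1938).

\bibitem{AG} M. Ancona and D. Gayet, Metric and spectral aspects of random complex divisors, preprint, 2023.

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

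\bibitem{DV} Y. Do and V. Vu, Central limit theorems for the real zeros of Weyl polynomials, arXiv:1707.09276.

\bibitem{DSZ} M. R. Douglas, B. Shiffman and S. Zelditch, Critical points and supersymmetric vacua I, Comm. Math. Phys. 252 (2004).

\bibitem{FY} R. Feng and D. Yao, Smallest distances between zeros of Gaussian analytic functions, arXiv:2604.26316.

\bibitem{G} D. Gayet, Systoles and Lagrangians of random complex algebraic hypersurfaces, J. Eur. Math. Soc.

\bibitem{H} L. K. Hua, \emph{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.

\bibitem{K} O. Kallenberg, \emph{Random measures, theory and applications}, Springer, 2017.

\bibitem{MY} M. Michelen and O. Yakir, Limit law for root separation in random polynomials, preprint, 2025.

\bibitem{M} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, J. Differential Geom. 94 (2013).

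\bibitem{MP} M. Mirzakhani and B. Petri, Lengths of closed geodesics on random surfaces of large genus, Comment. Math. Helv. 94 (2019).

\bibitem{NS} F. Nazarov and M. Sodin, Correlation functions for random complex zeroes: strong clustering and local universality, Comm. Math. Phys. 310 (2012).

\bibitem{W} S. A. Wolpert, The hyperbolic metric and the geometry of the universal curve, J. Differential Geom. 31 (1990).

\end{thebibliography}
\end{document}
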